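# Nonlinear future stability for the Einstein–Boltzmann system without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove future global nonlinear stability, without symmetry assumptions, for the Einstein–Boltzmann system with massive particles and a positive cosmological constant. The admissible cross-sections include hard spheres, Israel particles and the full range of soft potentials with bounded angular part. For hard spheres and Israel particles, we show that expanding Bianchi data of arbitrary size (with Wald's condition in type IX) give future complete, asymptotically de Sitter solutions. All of these are stable under general perturbations. We also construct inhomogeneous global solutions on every closed orientable 3-manifold in which the gas freezes out, rather than thermalizing, close to any prescribed even profile.

## 1. Introduction

### Previous results

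For Λ>0, future stability without symmetry is known in vacuum (Friedrich [6]), for fluids (Rodnianski–Speck [18], Speck [19], Oliynyk [16]) and for collisionless matter (Ringström [17]). Lee and Nungesser [11] list the case of a gas with collisions as open. To my knowledge, the state of the art is as follows.

* **Coupled system, global results.** All assume spatial homogeneity. Lee and Nungesser treated small data for Israel particles, first in Bianchi I [9] and then in all types except IX [10]. They also treated small Bianchi I data for σ=r^{-b}, 0≤b<3, where r is the relative momentum [11]. Lee, Lee and Nungesser [12] treated small Bianchi I data with hard potentials and Λ=0. Large homogeneous data were considered in [15], under different hypotheses on the collision kernel.
* **Coupled system, no symmetry.** Bancel and Choquet-Bruhat [3] proved local existence under strong regularity conditions on the kernel. See Lee–Rendall [13] for a discussion.
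* **Fixed backgrounds.** Strain, Taylor and Velozo Ruiz [20] proved stability without symmetry for the massless Boltzmann equation on prescribed FLRW spacetimes.

### What is new

**Main Theorem.** *Let Λ>0, and let the cross-section satisfy 0≤σ≤C(1+r^{-1}). Take expanding, locally homogeneous Einstein–Boltzmann data on a closed orientable 3-manifold. The data may have any Bianchi type (with Wald's condition in type IX), any shear, and a Schwartz distribution function of any size. Then all sufficiently close data, with no symmetry, have a development that is future causally geodesically complete and asymptotically de Sitter.*

This follows from the precise Theorems 1–3 below. The stability statement, Theorem 2, holds for all σ≤C(1+r^{-b}) with b<4 and does not need a homogeneous background. The restriction b<4 is natural, since for σ=r^{-b} with b≥4 the collision frequency is infinite. We do not treat massless particles, non-cutoff kernels, or cross-sections that are unbounded at high energy.

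The core of the proof is an existence theorem whose lifespan in conformal time is uniform up to future infinity. It has three ingredients.

1. We use a version of Oliynyk's conformal wave gauge [16]. In suitable unknowns, every singular term either has a good sign or is integrable.
2. We take momentum derivatives along Lorentz boosts, for which the collision operator obeys a Leibniz rule. Such a rule was obtained by Cao and Li [4] and used in [12]. It avoids differentiating post-collisional momenta, the difficulty analysed by Guo and Strain [7].
3. We prove a weighted Young-type inequality for the gain term that is uniform as the gas cools. (See [1] for Newtonian and [8] for relativistic estimates of this kind.) We then build a hierarchy of weights in which neither collisions nor gravitational forces lose derivatives or weights.

## 2. Setting and results

### 2.1 The equations

Choose units with Λ=3 and particle mass 1. The system is

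$$\mathrm{Ric}(g)=3g+S,\qquad S=T-\tfrac12(\mathrm{tr}_gT)\,g,\qquad \mathcal X f=\mathcal C(f,f).$$

Here f≥0 is a function on the future unit mass shell and $\mathcal X$ is the geodesic spray. In an orthonormal frame each fibre is the hyperboloid $p^0=\sqrt{1+|p|^2}$, with invariant measure $d\mu=dp/p^0$, and $T_{ac}=\int f\,p_ap_c\,d\mu$.

For p,q in a fibre, let r be the Minkowski length of p−q and put s=4+r². For a unit vector ω orthogonal to p+q, set

$$p'=\tfrac12(p+q+r\omega),\qquad q'=\tfrac12(p+q-r\omega),\qquad \cos\vartheta=\omega\cdot(p-q)/r .$$

Let dω be the uniform probability measure on this 2-sphere. Then

$$\mathcal C(F,G)(p)=\iint r\sqrt s\,\sigma(r,\vartheta)\,[F(p')G(q')-F(p)G(q)]\,d\omega\,d\mu(q)=:\mathcal C^+-\mathcal C^-.$$

Throughout, σ is measurable and

$$0\le\sigma(r,\vartheta)\le C(1+r^{-b})\quad\text{for some }1\le b<4. \tag{1}$$

Hard spheres (σ constant) and Israel particles (σ=σ₀(ϑ)/(rs), with σ₀ bounded) satisfy (1) with b=1. We put

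$$\alpha=\max(\tfrac12,\,b-3)<1.$$

The usual pre/post-collisional change of variables gives

$$\int\mathcal C^+(F,G)\,\varphi\,d\mu=\iiint r\sqrt s\,\sigma\,F(p)G(q)\,\varphi(p')\,d\omega\,d\mu(p)\,d\mu(q). \tag{2}$$

Hence 1 and $p^a$ are collision invariants, and the Boltzmann equation implies div T=0.

### 2.2 Variables and norms

Let Σ be a closed orientable 3-manifold with a smooth Riemannian metric γ. Since Σ is parallelizable, we may fix a global γ-orthonormal frame $D_A$, A=1,2,3. We write $D^I$ for products of these fields.

We work on (0,τ₀]×Σ with τ₀≤1. Here τ=e^{-t}, so **future infinity is τ=0**. Greek indices refer to the frame $D_0=\partial_\tau,D_1,D_2,D_3$. Write

$$g=\tau^{-2}h .$$

Call h *admissible* if $h_{00}<0$ and $(h_{AB})>0$. Then h is Lorentzian, $h^{00}<0$ and $(h^{AB})>0$. Greek indices are raised with h. The metric unknowns are

$$\eta_\nu=\tau^{-1}(h_{0\nu}+\delta^0_\nu),\qquad w_{AB}=-h_{00}h_{AB}.$$

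They determine h, and admissibility means w>0 and τη₀<1.

Let N and X be the lapse and shift of h. We use the h-orthonormal frame

$$e_0=N^{-1}(-\partial_\tau+X),\qquad e_i=\big((h_{AB})^{-1/2}\big)_i^{\,C}D_C,$$

and the g-orthonormal frame $E_a=\tau e_a$. Momenta are written $p^aE_a$. We regard f as a function of (τ,x,v), where

$$p^i=\tau v^i,\qquad p^0=\sqrt{1+\tau^2|v|^2}.$$

Put $\langle v\rangle=\sqrt{1+|v|^2}$ and $\kappa=p^0/\langle v\rangle$. For an integer n≥7 and i+j≤n define

$$W_{ij}=\langle v\rangle^{2n+4}\kappa^{2i+j}(p^0)^j,\qquad \|f\|_{n,\tau}^2=\sum_{|I|+|\beta|\le n}\|W_{|I||\beta|}\,D^I\partial_v^\beta f\|^2_{L^2(\Sigma\times\mathbb R^3)} .$$

At τ=1 the weight is simply $\langle v\rangle^{2n+4+j}$. For all τ≤1,

$$\max(\tau,\langle v\rangle^{-1})\le\kappa\le1,\quad W_{ij}\ge\langle v\rangle^4(p^0)^j,\quad \partial_\tau W_{ij}\ge0,\quad |\nabla_vW_{ij}|\lesssim W_{ij}/\langle v\rangle . \tag{3}$$

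Implicit constants never depend on τ.

A *state* U at time τ consists of (w,η,f) together with $\partial_\tau w$ and $\partial_\tau\eta$. With $\mathcal E_n(u)=\|u\|_{H^{n+1}}+\|\partial_\tau u\|_{H^n}$, put

$$|U|_n=\mathcal E_n(w)+\tau^{1/2}\mathcal E_n(\eta)+\|\eta\|_{H^n}+\|f\|_{n,\tau}.$$

Let $\mathcal S_n(R)$ be the set of states with

$$|U|_n\le R,\qquad w\ge R^{-1},\qquad 1-\tau\eta_0\ge R^{-1}.$$

For each τ this set is convex.

Let $\hat\nabla$ be the connection of −dτ²+γ, and set

$$\Gamma_\nu=h^{\lambda\mu}\big(\hat\nabla_\lambda h_{\mu\nu}-\tfrac12\hat\nabla_\nu h_{\lambda\mu}\big).$$

A *gauge source* is a smooth one-form ζ on (0,τ₀]×Σ such that $\zeta_\nu$, $D_\mu\zeta_\nu$ and $\zeta_0/\tau$ are bounded in every $H^m(\Sigma)$.

**Definition.** A solution of the Einstein–Boltzmann system on (0,τ₀]×Σ is *regular of order n* if it stays in some $\mathcal S_n(R)$ and Γ+2η is a gauge source.

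For example, de Sitter space $\tau^{-2}\big(-d\tau^2+\frac14(1+\tau^2)^2g_{S^3}\big)$ is regular of every order.

*Initial data* are triples (ḡ,k,f₀), consisting of a Riemannian metric, a second fundamental form and a function f₀≥0, that satisfy

$$\mathrm{Scal}(\bar g)+(\mathrm{tr}\,k)^2-|k|^2=2T(E_0,E_0)+6,\qquad \mathrm{div}\,k-d\,\mathrm{tr}\,k=T(E_0,\cdot).$$

Our sign convention is that tr k>0 means expansion.

### 2.3 Results

In all four theorems n≥8 and σ satisfies (1).

**Theorem 1 (asymptotics).** *A regular solution of order n has the following properties.*

(a) *The τ-slices are Cauchy surfaces, and all causal geodesics are future complete.*

(b) *There is a Riemannian metric $\gamma_\infty$ with $\|h-(-d\tau^2+\gamma_\infty)\|_{H^n}\lesssim\tau$. In the frame $E_a$ we have $k_{ij}=\delta_{ij}+O(\tau)$, and the curvature tensor of g differs from that of de Sitter space by O(τ).*

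(c) *There is $f_\infty\ge0$ with $\|\langle v\rangle^4(f-f_\infty)\|_{H^{n-1}(\Sigma\times\mathbb R^3)}\lesssim\tau^{1-\alpha}$. In the frame $E_a$,*

$$T_{00}=\tau^3\Big(\int f_\infty\,dv+O(\tau^{1-\alpha})\Big),\qquad T_{0i}=O(\tau^4),\qquad T_{ij}=O(\tau^5).$$

**Theorem 2 (stability).** *Let U° be a regular solution of order n+1, with data (ḡ°,k°,f₀°) at τ₀. There are ε₀,C>0 such that all initial data with*

$$\varepsilon:=\|\bar g-\bar g^\circ\|_{H^{n+1}}+\|k-k^\circ\|_{H^n}+\|f_0-f_0^\circ\|_{n,\tau_0}\le\varepsilon_0$$

*have a development U on (0,τ₀]×Σ that is regular of order n and satisfies*

$$\sup_{0<\tau\le\tau_0}|U-U^\circ|_n\le C\varepsilon .$$

*It is the only regular development of order n with the same gauge source and the same η(τ₀) as U°.*

Call data *locally homogeneous* if they lift to left-invariant data on a Lie group 𝖦 that is the universal cover of Σ. *Wald's condition* requires the scalar curvatures of all left-invariant metrics with the same volume form as ḡ to have supremum less than 2Λ=6. It is automatic unless 𝖦=SU(2), that is, in type IX, because otherwise all these curvatures are nonpositive [14, 21].

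**Theorem 3 (large homogeneous data).** *Let b=1. Consider locally homogeneous initial data with tr k>0 and f₀ Schwartz in v, satisfying Wald's condition. They have a development on (0,1]×Σ that is regular of every order.*

**Theorem 4 (inhomogeneous data, any topology).**

(a) *Given γ and M, there are $\tau_*,C>0$ with the following property. If $\tau_0\le\tau_*$ and the initial data satisfy*

$$\|\tau_0^2\bar g-\gamma\|_{H^{n+1}}+\tau_0\|k-\bar g\|_{H^n}\le M\tau_0^{1/2},\qquad\|f_0\|_{n,\tau_0}\le M,$$

*then they have a regular development of order n, and $\|\langle v\rangle^4(f_\infty-f_0)\|_{H^{n-1}}\le C\tau_0^{1-\alpha}$.*

(b) *Let F≥0 be any Schwartz function on Σ×ℝ³ that is even in v. For suitable γ and M, such data with f₀=F exist for all small τ₀.*

In Theorem 4 the gas is dilute compared with Λ, but its density contrast can be arbitrarily large. The final states $f_\infty$ approximate every such F, so they need not be Maxwellian, isotropic or homogeneous.

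## 3. The collision operator

Define

$$Q^\pm=\frac{\mathcal C^\pm}{\tau p^0},\qquad Q=Q^+-Q^-,$$

acting on functions of v. We use the elementary inequalities

$$p^0/q^0\le s\le4p^0q^0,\qquad |p'|\le|p|+|q|. \tag{4}$$

The first two follow from $s=2(1+p^0q^0-\sum p^iq^i)$, using $q^0-|q|\ge1/(2q^0)$ and $1+|p||q|\le p^0q^0$. The last follows from energy conservation, because $x\mapsto\sqrt{1+x^2}-1$ is increasing and superadditive on [0,∞).

Put $\mathcal T\varphi(p,q)=\int\varphi(p')\,d\omega$. This is symmetric in p and q.

**Lemma 5.** *For every nonincreasing function m≥0 and every q,*

$$\int m(r)\,|\mathcal T\varphi(p,q)|^2\,s^{-1/2}d\mu(p)\le16\int m(r)\,|\varphi(p)|^2\,s^{-1/2}d\mu(p).$$

*Proof.* By Lorentz invariance, take q at rest. Put $y=p^0-1=r^2/2$ and $y'=p'^0-1$, and regard m as a function of y. In polar coordinates, $s^{-1/2}d\mu$ is a constant multiple of $y^{1/2}dy$ times area measure on S².

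Since $p'-q=\frac12(p-q+r\omega)$, we have y'=y(1+cos ϑ)/2. Thus y' is uniformly distributed on [0,y] under dω. By Cauchy–Schwarz,

$$|\mathcal T\varphi|^2\le4\int(y'/y)^{3/4}|\varphi(p')|^2d\omega .$$

After averaging over the direction of p, the distribution of p' is rotation invariant. Let Φ(y') be the spherical mean of |φ|². Up to the common normalizing constant, the left side of the lemma is at most

$$4\int_0^\infty m(y)\,y^{-5/4}\int_0^y y'^{3/4}\Phi(y')\,dy'\,dy\le16\int_0^\infty m(y')\,\Phi(y')\,y'^{1/2}dy'.\qquad\blacksquare$$

**Lemma 6.** *Let $W=\langle v\rangle^{l}(p^0)^{l'}$ with l≥1 and l'≥0. With all norms taken in v,*

$$\|WQ^\pm(F,G)\|_2\lesssim\tau^{3-b}\Big(\|WF\|_2\|\langle v\rangle G\|_1+\|\langle v\rangle F\|_1\|WG\|_2+\min\{\|WF\|_2\|G\|_\infty,\ \|F\|_\infty\|WG\|_2\}\Big).$$

*If b=1, the last term may be omitted.*

*Proof.* We may assume F,G≥0. In this proof, norms are taken with respect to dp. Let ψ≥0 with ‖ψ‖₂=1. The pairing of $W\mathcal C^+/p^0$ with ψ is (2) with φ=Wψ. For $\mathcal C^-$, replace φ(p') by φ(p). We split the integral into two regions.

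*The region r≥τ, or all r if b=1.* Here $r\sqrt s\,\sigma\lesssim\tau^{1-b}s$, and $s\,d\mu\,d\mu\le4\,dp\,dq$. So the loss term contributes at most $C\tau^{1-b}\|WF\|_2\|G\|_1$.

For the gain term, write $W\psi=\tilde W\tilde\psi$, where $\tilde W=(p^0)^{-3/4}W$ and $\tilde\psi=(p^0)^{3/4}\psi$. The function $\tilde W=\langle v\rangle^{l-3/4}(p^0)^{l'}\kappa^{-3/4}$ is nondecreasing in |p| and doubling, uniformly in τ. Hence (4) gives

$$\tilde W(p')\lesssim\tilde W(p)+\tilde W(q).$$

Lemma 5 with m=1, together with the bounds on s in (4), gives

$$\|(p^0)^{-3/4}\mathcal T\tilde\psi(\cdot,q)\|_2\lesssim(q^0)^{1/2}.$$

Therefore

$$\iint F(p)G(q)\tilde W(p)\,\mathcal T\tilde\psi(p,q)\,dp\,dq\lesssim\|WF\|_2\|\langle v\rangle G\|_1 .$$

The term with $\tilde W(q)$ is estimated in the same way, by the symmetry of $\mathcal T$.

*The region r<τ.* The hyperbolic distances from q to p and to p' are at most r. The hyperbolic gradients of log p⁰ and log⟨v⟩ have length at most 1 and 1/τ respectively. So W(p), W(q) and W(p') are comparable.

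Also $r\sqrt s\,\sigma\lesssim m(r)s^{-1/2}$, where $m=r^{1-b}1_{r<\tau}$ is nonincreasing. Both marginals of the measure $m\,s^{-1/2}d\mu(p)\,d\mu(q)$ equal $c_\tau\,d\mu$, where

$$c_\tau\lesssim\int_0^\tau r^{3-b}dr\lesssim\tau^{4-b}.$$

Take out either $\|G\|_\infty$ or $\|F\|_\infty$, and apply Cauchy–Schwarz in this measure. By Lemma 5 and dμ≤dp, the gain and loss terms both contribute at most $C\tau^{4-b}$ times the minimum in the statement.

Finally, substitute dp=τ³dv and divide by τ. ∎

Next let $B_i=p^0\partial_{v^i}=\tau p^0\partial_{p^i}$. At fixed τ this field generates a one-parameter group of boosts. For a Lorentz transformation L we have $\mathcal C(F,G)\circ L=\mathcal C(F\circ L,G\circ L)$. Differentiating in L gives, for test functions,

$$B_i\mathcal C(F,G)=\mathcal C(B_iF,G)+\mathcal C(F,B_iG). \tag{5}$$

No derivative of σ occurs. By induction, $|B^J(1/p^0)|\lesssim1/p^0$ and

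$$B^J=(p^0)^{|J|}\partial_v^J+\sum_{|\beta|<|J|}c_{J\beta}\,(p^0)^{|\beta|}\partial_v^\beta . \tag{6}$$

The $c_{J\beta}$ are polynomials in τ and $p^i/p^0$, hence bounded. Since (6) is triangular and κ≤1,

$$\|f\|_{n,\tau}\simeq\sum_{|I|+|J|\le n}\|\langle v\rangle^{2n+4}\kappa^{2|I|+|J|}D^IB^Jf\|_{L^2}. \tag{7}$$

**Lemma 7.** *For n≥7, $\|Q(f,\tilde f)\|_{n,\tau}\lesssim\tau^{3-b}\|f\|_{n,\tau}\|\tilde f\|_{n,\tau}$.*

*Proof.* By density, it suffices to treat test functions. Fix I and J, and let $W=\langle v\rangle^{2n+4}\kappa^{2|I|+|J|}$. In an orthonormal frame, Q has no explicit dependence on x. So by (5) it suffices to bound $\|WQ(F,G)\|_{L^2_{x,v}}$ for

$$F=D^{I_1}B^{J_1}f,\qquad G=D^{I_2}B^{J_2}\tilde f,\qquad |I_1|+|I_2|=|I|,\quad |J_1|+|J_2|\le|J|.$$

The weight W is no larger than the weights assigned to F and G in (7). Apply Lemma 6 at each x, and use $\|\langle v\rangle G\|_1\lesssim\|\langle v\rangle^3G\|_2$.

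Consider the term $\|WF\|_{L^2_v}\|\langle v\rangle^3G\|_{L^2_v}$.

* If G has order at most n−2, put the second factor in $L^\infty_x$, using $H^2(\Sigma)\subset L^\infty$ and (3).
* Otherwise F has order at most 1, and W is at most $\kappa^{n-1}\le\kappa^4$ times the weight of F. Two more x-derivatives change the weight in (7) by exactly κ⁴. So WF is controlled in $H^2_xL^2_v$, and we put the first factor in $L^\infty_x$.

The second term of Lemma 6 is symmetric to this one. In the third, put the factor of lower order in $L^\infty_{x,v}$. This is allowed by (3), since $H^4(\Sigma\times\mathbb R^3)\subset L^\infty$ and ⌊n/2⌋+4≤n. ∎

## 4. The transport operator

Let ∇ be the connection of h, and put $\Omega_{aci}=h(\nabla_{e_a}e_c,e_i)$.

Up to parametrization, unit timelike g-geodesics are the zero-energy orbits of the Hamiltonian $\frac12(h^{-1}(\pi,\pi)+\tau^{-2})$. Their velocity is $V=v^ae_a$, with $v^0=p^0/\tau$. They satisfy $\nabla_VV=\tau^{-3}\nabla\tau$, and the right side is parallel to e₀. Hence

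$$\mathcal X=\tau^2\big(v^ae_a-\Omega_{aci}v^av^c\,\partial_{v^i}\big).$$

After multiplication by $N/(\tau p^0)$, the Boltzmann equation becomes $\mathcal Lf=NQ(f,f)$, where

$$\mathcal L=-\partial_\tau+X+N\frac{p^i}{p^0}e_i-N\Big(\frac{\Omega_{00i}}{\tau}p^0+(\Omega_{0ji}+\Omega_{j0i})v^j+\Omega_{jki}\frac{v^jp^k}{p^0}\Big)\partial_{v^i}. \tag{8}$$

Since $N^{-2}=-h^{00}=1-\tau\eta^0$ and $\Omega_{00i}=e_i(\log N)$,

$$\tau^{-1}\Omega_{00i}=\tfrac12N^2e_i(\eta^0). \tag{9}$$

At fixed τ, the field $\mathcal L+\partial_\tau$ is a finite sum of *elementary fields*

$$Y=u(x)\,z\,D_A\quad\text{or}\quad Y=u(x)\,\ell\,\partial_{v^i},\qquad z\in\{1,\ p^j/p^0\},\quad\ell\in\{p^0,\ v^j,\ v^jp^k/p^0\}.$$

For β≠0 the symbols satisfy

$$|z|\le1,\quad|\partial_v^\beta z|\lesssim\tau(p^0)^{-|\beta|},\qquad|\ell|\le p^0/\kappa,\quad|\partial_v^\beta\ell|\lesssim(p^0)^{1-|\beta|}. \tag{10}$$

**Lemma 8.** *Let n≥7, let Y be elementary, and let i=|I| and j=|β| satisfy i+j≤n. Then*

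$$\|W_{ij}[D^I\partial_v^\beta,Y]f\|_{L^2}+\|uf\|_{n,\tau}\lesssim\|u\|_{H^n}\|f\|_{n,\tau},$$

$$\|Yf\|_{n,\tau}\lesssim\|u\|_{H^n}\|f\|_{n+1,\tau},\qquad|\mathrm{div}_{x,v}Y|+|Y\log W_{ij}|\lesssim\|u\|_{H^n}.$$

*Proof.* The commutator $[D^I,D_A]$ has order at most i and smooth coefficients, so it is harmless. Consider a Leibniz term with i₁ derivatives on u and j₁ derivatives on the symbol, where i₁+j₁≥1.

For the two kinds of field, the remaining derivative of f has type (i',j')=(i−i₁+1, j−j₁) and (i−i₁, j−j₁+1) respectively. The corresponding ratios of weights are

$$W_{ij}/W_{i'j'}=\kappa^{2i_1+j_1-2}(p^0)^{j_1}\qquad\text{and}\qquad\kappa^{2i_1+j_1-1}(p^0)^{j_1-1}.$$

By (10) and τ≤κ, in both cases this ratio times the differentiated symbol is $O(\kappa^{2\max(i_1-1,0)})$.

If i₁≤n−2, put the derivative of u in $L^\infty$. Otherwise i'+j'≤2 and there is a spare factor κ⁴. Since $\kappa^4W_{i'j'}=W_{i'+2,j'}$, we can put the derivative of f in $L^\infty_xL^2_v$. The product uf is treated in the same way, with spare factor $\kappa^{2i_1}$.

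At level n+1, the weights of types (i+1,j) and (i,j+1) equal $(p^0)^2W_{ij}$ and $\langle v\rangle(p^0)^2W_{ij}$. They therefore control $W_{ij}YD^I\partial_v^\beta f$, which gives the bound for Yf. The last inequality follows from (3) and (10). ∎

## 5. The reduced Einstein equations

Fix a gauge source ζ, and put $Z=\Gamma+2\eta-\zeta$. Define the moments

$$\mathfrak m_{ac}=\int f\,\frac{p_ap_c}{p^0}\,dv .$$

By (3), $\|\mathfrak m\|_{H^n}\lesssim\|f\|_{n,\tau}$.

Call an expression *tame* if it is a function of

$$\tau,\ x,\ w,\ \eta,\ D_\mu w,\ \tau D_\mu\eta,\ \mathfrak m,\ \zeta,\ D_\mu\zeta,\ \zeta_0/\tau$$

that is smooth for w>0, τη₀<1 and 0≤τ≤1, **including at τ=0**. Write ≡ for equality modulo tame expressions. By the standard composition estimates and convexity, a tame expression defines a bounded Lipschitz map from $\mathcal S_n(R)$ to $H^n$, uniformly in τ.

The following expressions are tame:

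* h, h⁻¹, $D_\mu h$, N, X, the frame coefficients, and Ω;
* $\zeta^0/\tau=\eta^\nu\zeta_\nu-\zeta_0/\tau$;
* $S_{\mu\nu}$, because $T(e_a,e_c)=\tau\,\mathfrak m_{ac}$.

Let $P=(h^{\lambda\mu}/h^{00})D_\lambda D_\mu$, acting on components.

**Lemma 9.** *There are tame expressions Φ₁ and Φ₂ such that the equation*

$$(\mathrm{Ric}(g)-3g-S)_{\mu\nu}=\nabla_{(\mu}Z_{\nu)}-\tau^{-1}Z^0h_{\mu\nu} \tag{11}$$

*is equivalent to*

$$Pw-\frac2\tau\partial_\tau w=\Phi_1,\qquad\tau P\eta=\Phi_2 .$$

*Proof.* We have $\Box_h\tau=-\Gamma^0$ and $h^{00}+1=\tau\eta^0$. The conformal transformation law therefore gives

$$\mathrm{Ric}(g)-3g=\mathrm{Ric}(h)+\frac2\tau\nabla^2\tau-\frac1\tau(\Gamma^0+3\eta^0)h .$$

With $\hat\Box=h^{\lambda\mu}\hat\nabla_\lambda\hat\nabla_\mu$, the usual wave gauge identity reads

$$\mathrm{Ric}(h)_{\mu\nu}\equiv-\tfrac12\hat\Box h_{\mu\nu}+\nabla_{(\mu}\Gamma_{\nu)}.$$

The one-form τη is dual to $\partial_\tau+\nabla\tau$. Its symmetrized derivative is thus $\nabla^2\tau+\frac12\partial_\tau h$. When we substitute Γ=Z+ζ−2η, the terms in ∇²τ cancel, and (11) becomes

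$$-\hat\Box h_{\mu\nu}-\frac2\tau\partial_\tau h_{\mu\nu}+\frac4\tau\delta^0_{(\mu}\eta_{\nu)}-\frac2\tau\eta^0h_{\mu\nu}\equiv0 .$$

Divide by $-h^{00}$, whose reciprocal is 1+τ·(tame), and use $\eta^0=-\eta_0+\tau\eta^\nu\eta_\nu$. With $\tilde P=P-\frac2\tau\partial_\tau$, we obtain

$$\tilde Ph_{\mu\nu}+\frac4\tau\delta^0_{(\mu}\eta_{\nu)}+\frac2\tau\eta_0h_{\mu\nu}\equiv0. \tag{12}$$

Take μ=0, so that $h_{0\nu}=-\delta^0_\nu+\tau\eta_\nu$. Since $h^{0A}=\tau\eta^A$,

$$\tilde Ph_{0\nu}\equiv\tau P\eta_\nu-\frac2\tau\eta_\nu .$$

The other two terms in (12) sum to $\frac2\tau\eta_\nu+2\eta_0\eta_\nu$. Hence these components of (12) say τPη≡0.

Equation (12) also gives

$$\tilde Ph_{00}\equiv\frac2\tau\eta_0h_{00},\qquad \tilde Ph_{AB}\equiv-\frac2\tau\eta_0h_{AB}.$$

So the singular terms cancel in $\tilde P(h_{00}h_{AB})$, and $\tilde Pw\equiv0$. Each step is reversible, since $h_{00}\ne0$. ∎

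The *reduced system* is $\mathcal A_UU=\mathcal N(U)$, where

$$\mathcal A_VU=\Big(P_Vw-\frac2\tau\partial_\tau w,\ \ \tau P_V\eta,\ \ \mathcal L_Vf\Big),\qquad\mathcal N(U)=\big(\Phi_1,\ \Phi_2,\ NQ(f,f)\big).$$

The subscript V indicates the state from which the coefficients are computed. We measure right-hand sides by

$$[F]_n=\|F_1\|_{H^n}+\tau^{-1/2}\|F_2\|_{H^n}+\|F_3\|_{n,\tau}.$$

By (9), each coefficient u of an elementary field in (8) is a sum of tame terms and tame multiples of $D_A\eta$. As a map from $\mathcal S_n(R)$ to $H^n$, it is therefore bounded and Lipschitz with constant $C_R\tau^{-1/2}$.

Combining this with Lemmas 7 and 8 gives, for n≥7 and $U,V\in\mathcal S_n(R)$,

$$[\mathcal N(U)]_n\le C_R\tau^{-\alpha},\qquad[\mathcal N(U)-\mathcal N(V)]_n\le C_R\tau^{-\alpha}|U-V|_n, \tag{13}$$

$$[(\mathcal A_U-\mathcal A_V)\tilde U]_n\le C_R\tau^{-\alpha}|U-V|_n\,|\tilde U|_{n+1}. \tag{14}$$

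In (14) we also used that $P_U-P_V$ contains no term in $\partial_\tau^2$.

## 6. Existence with a uniform lifespan

A *path* is a τ-dependent state whose entries $\partial_\tau w$ and $\partial_\tau\eta$ are the actual derivatives of w and η.

**Lemma 10.** *Let n≥7, and let V be a path in $\mathcal S_n(R)$ on an interval with right endpoint τ₁. Let $[F]_n$ be locally integrable. For any state at τ₁ of finite norm, the linear problem $\mathcal A_VU=F$ has a unique solution for τ≤τ₁, and*

$$|U(\tau)|_n\le C_0\exp\Big(C_R\int_\tau^{\tau_1}\bar\tau^{-1/2}d\bar\tau\Big)\Big(|U(\tau_1)|_n+\int_\tau^{\tau_1}[F]_n\,d\bar\tau\Big). \tag{15}$$

*The constant C₀≥1 depends on V only through upper and lower bounds for the positive matrix $-h^{AB}/h^{00}$.*

*Proof.* For u=w or u=η, use the energy

$$\sum_{|I|\le n}\int_\Sigma\Big(|\partial_\tau D^Iu|^2-\frac{h^{AB}}{h^{00}}D_AD^Iu\,D_BD^Iu+|D^Iu|^2\Big).$$

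Both h and $D_\mu h$ are bounded in $H^n$ by $C_R$, so the standard wave energy estimate applies. The term $-\frac2\tau\partial_\tau w$ commutes with $D^I$. It contributes $\frac4\tau\sum\|\partial_\tau D^Iw\|_2^2\ge0$ to the τ-derivative of the energy, so it can be dropped when integrating towards smaller τ. This gives the bound for $\mathcal E_n(w)$.

For η we get

$$\mathcal E_n(\eta)(\tau)\le C_0e^{C_R(\tau_1-\tau)}\Big(\mathcal E_n(\eta)(\tau_1)+\int_\tau^{\tau_1}\bar\tau^{-1}\|F_2\|_{H^n}d\bar\tau\Big).$$

Multiply by $\tau^{1/2}$ and use $\tau\le\bar\tau\le\tau_1$. This bounds $\tau^{1/2}\mathcal E_n(\eta)$. Since $\tau^{-1/2}$ is integrable, integrating $\partial_\tau\eta$ then bounds $\|\eta\|_{H^n}$.

For f, apply $D^I\partial_v^\beta$ to the equation, multiply by $W_{ij}^2D^I\partial_v^\beta f$, and integrate. The term containing $\partial_\tau W_{ij}\ge0$ has a favourable sign. Lemma 8 gives

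$$-\frac d{d\tau}\|f\|_{n,\tau}\le C_R\tau^{-1/2}\|f\|_{n,\tau}+\|F_3\|_{n,\tau}.$$

This proves (15) for smooth coefficients and for smooth data and sources compactly supported in v. In that case existence follows from linear wave theory and the method of characteristics, since the force grows at most linearly in v. The general case follows by approximation and weak compactness on compact τ-intervals. Uniqueness follows from the undifferentiated energy estimates. ∎

**Proposition 11.** *Let n≥8 and M≥1. There are R,δ>0, depending only on M, n, σ, the reference geometry and the bounds for ζ, with the following property. Every state in $\mathcal S_n(M)$, at any time τ₁≤τ₀, launches a solution of the reduced system that stays in $\mathcal S_n(R)$ on*

$$J=[\tau_1-\delta,\tau_1]\cap(0,\tau_1].$$

*Solutions that stay in some $\mathcal S_n(R')$ are unique.*

In particular, if τ₁≤δ, the solution is global to the future.

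*Proof.* The values of h for states in $\mathcal S_n(M)$ lie in a compact set of admissible matrices that does not depend on τ₁. Fix a compact admissible neighbourhood 𝒦 of this set. Let C₀ be the constant in (15) for metrics with values in 𝒦, and put R=4C₀M.

Let 𝔅 be the set of paths on J that lie in $\mathcal S_n(R)$ and have the prescribed values of w and η at τ₁. It contains the path with (w,η,f) constant, by the monotonicity in (3). For V∈𝔅, let Ψ(V) be the solution of $\mathcal A_VU=\mathcal N(V)$ with the full prescribed state at τ₁.

Paths in 𝔅 satisfy $|\partial_\tau h|\le C_R$, so their metrics take values in 𝒦 if δ is small. Also $\int_J\tau^{-\alpha}d\tau\le\delta^{1-\alpha}/(1-\alpha)$, whatever τ₁ is. By (13) and (15), for small δ,

$$|\Psi(V)|_n\le C_0e^{C_R\delta^{1/2}}(M+C_R\delta^{1-\alpha})\le R .$$

Along Ψ(V), both w and τη change by O(Rδ). So the two lower bounds defining $\mathcal S_n(R)$ also hold, and Ψ maps 𝔅 to itself.

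For U=Ψ(V) and U'=Ψ(V'),

$$\mathcal A_V(U-U')=\mathcal N(V)-\mathcal N(V')-(\mathcal A_V-\mathcal A_{V'})U'. \tag{16}$$

Apply (13)–(15) at level n−1≥7. This gives

$$\sup_J|U-U'|_{n-1}\le C_R\delta^{1-\alpha}\sup_J|V-V'|_{n-1}.$$

For small δ the iterates therefore converge at level n−1. By weak lower semicontinuity, the limit lies in $\mathcal S_n(R)$ at each time, and it solves the reduced system. Uniqueness follows from (16) and Grönwall's inequality. ∎

**From geometric data to a state.** Suppose we are given (ḡ,k,f₀) and a choice of η(τ₀) with τ₀η₀<1. Set

$$h_{AB}=\tau_0^2\bar g_{AB},\qquad\partial_\tau h_{AB}=2\tau_0(\bar g-Nk)_{AB}+\tau_0^2(\mathrm{Lie}_X\bar g)_{AB}. \tag{17}$$

The derivatives $\partial_\tau h_{0\nu}$ enter $\Gamma_0$ and $\Gamma_A$ only through $\frac12h^{00}\partial_\tau h_{00}$ and $h^{00}\partial_\tau h_{0A}$ respectively. So there is a unique $\partial_\tau\eta(\tau_0)$ for which Z(τ₀)=0. The resulting state is a locally Lipschitz function of the data, in the norms of Theorem 2.

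**Proposition 12.** *Let n≥8. A solution of the reduced system in $\mathcal S_n(R)$, launched in this way from initial data, satisfies f≥0 and Z=0. Hence it solves the Einstein–Boltzmann system.*

*Proof.* Work on a compact τ-interval. The equations show that $\partial_\tau f$ is bounded at level n−1, that $\partial_\tau^2h\in L^\infty H^{n-1}$, and that $\partial_\tau^3h\in L^\infty H^{n-2}$. In particular $h\in W^{3,\infty}$, which justifies the computations below.

Let $f_-=\max(-f,0)$. Then

$$\tfrac12\mathcal L(f_-^2)\le Nf_-\big(Q^+(f_-,|f|)+Q^+(|f|,f_-)+Q^-(f_-,|f|)\big).$$

Multiply by $\langle v\rangle^8$ and integrate. Apply Lemma 6 with $W=\langle v\rangle^4$, using that f is bounded and $\langle v\rangle^4f\in L^\infty_xL^2_v$. This gives

$$-\frac d{d\tau}\|\langle v\rangle^4f_-\|_2^2\le C\|\langle v\rangle^4f_-\|_2^2 .$$

Hence f≥0.

The trace reverse of the left side of (11) is Ein(g)+3g−T, which is divergence free. Therefore Z satisfies a linear homogeneous wave equation with principal part $\Box_h$ and bounded coefficients.

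On the initial slice Z=0. There the $(e_0,\cdot)$ components of the trace reverse of the right side of (11) equal $\frac12\nabla_{e_0}Z$, and they vanish by the constraints. So Z has zero Cauchy data and vanishes identically. ∎

Taking τ₀=1, ζ=0 and η(1)=0, Propositions 11 and 12 also give local existence for data of any size, for every cross-section satisfying (1).

## 7. Proofs of Theorems 1, 2 and 4

A regular solution solves the reduced system with its own gauge source ζ=Γ+2η.

### Proof of Theorem 2

Use the gauge source of U°, and set η(τ₀)=η°(τ₀). Then $|U-U^\circ|_n\le C\varepsilon$ at τ₀.

Choose M and ε₁>0 so that, at every τ, the inequality $|U-U^\circ|_n\le\varepsilon_1$ implies $U\in\mathcal S_n(M)$. Let R and δ be given by Proposition 11.

Suppose U exists and stays in $\mathcal S_n(R)$ on an interval with right endpoint τ₀. On that interval,

$$\mathcal A_U(U-U^\circ)=\mathcal N(U)-\mathcal N(U^\circ)-(\mathcal A_U-\mathcal A_{U^\circ})U^\circ .$$

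Since $|U^\circ|_{n+1}$ is bounded, (13)–(15) give

$$|U-U^\circ|_n(\tau)\le C\varepsilon+C\int_\tau^{\tau_0}\bar\tau^{-\alpha}|U-U^\circ|_n\,d\bar\tau .$$

Because α<1, Grönwall's inequality yields $|U-U^\circ|_n\le C_*\varepsilon$, where $C_*$ does not depend on the interval.

Choose ε₀ with $C_*\varepsilon_0\le\varepsilon_1$. Then U in fact stays in $\mathcal S_n(M)$, so Proposition 11 extends it by a further step δ within $\mathcal S_n(R)$. Finitely many steps cover (0,τ₀]. By Proposition 12, U is a regular solution. Uniqueness follows from Proposition 11. ∎

### Proof of Theorem 1

(a) The metric h takes values in a compact set of admissible matrices. So causal curves parametrized by τ have bounded γ-speed, and the slices are Cauchy surfaces.

Timelike geodesics are the characteristics of (8). Null geodesics satisfy the same equations with $p^0=\tau|v|$. In both cases (9) gives

$$|dv/d\tau|\lesssim\tau^{-1/2}\langle v\rangle .$$

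Thus v and p⁰ stay bounded along each geodesic, and the geodesic extends until τ→0. Its affine parameter λ satisfies $|d\tau/d\lambda|=\tau p^0/N\lesssim\tau$. Hence λ→∞.

(b) The derivative $\partial_\tau h$ is bounded in $H^n$, and $h_{0\nu}+\delta_\nu^0=\tau\eta_\nu$. This gives the convergence of h. The limit $\gamma_\infty$ is positive definite because w≥1/R. Also $k(E_i,E_j)=N^{-1}\delta_{ij}+\tau\Omega_{i0j}$.

By the conformal transformation law, the frame components of Riem(g) equal $-h^{00}=1+O(\tau)$ times those of constant curvature 1, up to an error

$$O\big(\tau|\nabla^2\tau|+\tau^2|\mathrm{Riem}(h)|\big).$$

Here ∇²τ is bounded. Equation (12) gives $\partial_\tau^2h=O(1/\tau)$, and all other second derivatives of h are bounded. So the error is O(τ).

(c) Lemmas 7 and 8 give $\|\partial_\tau f\|_{n-1,\tau}\le C_R\tau^{-\alpha}$. Integrating in τ and using (3) gives the convergence of f, with a constant depending only on R and the fixed parameters. The estimates for T follow from $T(E_a,E_c)=\tau^3\mathfrak m_{ac}$, $p^i=\tau v^i$ and $\langle v\rangle^{-2}\in L^2(\mathbb R^3)$. ∎

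### Proof of Theorem 4

(a) Take ζ=0 and η(τ₀)=0, so that N=1 and X=0 initially. By (17) and the hypothesis, $\partial_\tau h_{AB}$ and the spatial derivatives $\hat\nabla_Ah$ are $O(\tau_0^{1/2})$ in $H^n$. The condition Z=0 then gives

$$\tau_0\,\partial_\tau\eta_\nu=\partial_\tau h_{0\nu}=O(\tau_0^{1/2})\quad\text{in }H^n .$$

For small τ₀, the initial state therefore lies in $\mathcal S_n(M')$, with M' independent of τ₀. Take $\tau_*\le\delta(M')$. Propositions 11 and 12 give the development, and the proof of Theorem 1(c) gives the estimate for $f_\infty-f_0$.

(b) Every closed 3-manifold carries a metric of constant negative scalar curvature [2, 5]. Choose γ with Scal(γ)=−6, and set

$$\bar g=\tau_0^{-2}\phi^4\gamma,\qquad k=\sqrt{1+\tau_0^2}\;\bar g,\qquad f_0=F.$$

The momentum constraint holds because F is even in v. The Hamiltonian constraint is

$$\phi^{-5}(-8\Delta_\gamma\phi-6\phi)+6=2\tau_0\int F\sqrt{1+\tau_0^2|v|^2}\,dv .$$

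At τ₀=0 it is solved by φ=1. The linearization there is the isomorphism $-8\Delta_\gamma+24:H^{n+1}\to H^{n-1}$. The implicit function theorem gives a solution φ=1+O(τ₀) in $H^{n+1}$.

The geometric quantity in (a) is then O(τ₀), and $\|F\|_{n,\tau_0}\le\|F\|_{n,1}$. ∎

## 8. Proof of Theorem 3

**Step 1: the homogeneous system.** On the group 𝖦 we seek

$$g=-dt^2+\bar g(t)=\tau^{-2}(-d\tau^2+h_\tau),$$

with data at τ=1. In this section $e_i$ denotes a left-invariant $h_\tau$-orthonormal frame with $\partial_\tau e_i=\chi_{ij}e_j$, where χ is symmetric. In the frame $E_i=\tau e_i$, the second fundamental form is K=I+τχ. The spatial Ricci equations and (8) read

$$\partial_tK=-\mathrm{Ric}(\bar g)-(\mathrm{tr}K)K+3I+(S_{ij}), \tag{18}$$

$$-\partial_\tau f-\Big(\chi_{ij}v^j+\Omega_{jki}\frac{v^jp^k}{p^0}\Big)\partial_{v^i}f=Q(f,f). \tag{19}$$

The coefficients $\Omega_{jki}$ and the frame components of $\tau^{-2}\mathrm{Ric}(\bar g)$ are smooth functions of the frame matrix e∈GL(3).

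Fix n≥8. The iteration of Proposition 11 applies, with ordinary differential equations for (e,χ) in place of the wave equations, and with f independent of x. It gives a unique local solution. This solution continues past any positive τ as long as e, e⁻¹, χ and $\|f\|_{n,\tau}$ remain bounded. As in Proposition 12, f≥0.

The constraints propagate. Indeed, put $\mathcal G=\mathrm{Ein}(g)+3g-T$. Equation (18) gives $\mathcal G_{ij}=\mathcal G_{00}\delta_{ij}$. Then div 𝒢=0 is a linear homogeneous system of ordinary differential equations for $\mathcal G_{0a}$, with zero initial data.

**Step 2: the geometry.** We follow Wald [21]. Put H=tr K/3, $\hat K=K-HI$, $\rho=T(E_0,E_0)$ and $\mathsf a=\exp\int_0^tH$.

By Wald's condition and scaling, $\mathrm{Scal}(\bar g)\le6c\,\mathsf a^{-2}$ for some constant 0≤c<1. The Hamiltonian constraint gives

$$0\le|\hat K|^2+2\rho=6(H^2-1)+\mathrm{Scal}(\bar g)\le6(H^2-1+c\,\mathsf a^{-2}). \tag{20}$$

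As long as H>0 we have 𝖺≥1, and hence $H\ge\sqrt{1-c}$. By continuity this bound persists, so 𝖺 grows exponentially. By (20), $1-H\le\mathsf a^{-2}$, and the right side is integrable in t. Thus $\mathsf a\gtrsim e^t$ and 1−H≲τ².

Since $S(E_0,E_0)=\int f\,((p^0)^2-\frac12)\,d\mu\ge0$, the Raychaudhuri equation gives

$$\partial_tH\le1-H^2\le-2(H-1).$$

Therefore |H−1|≲τ², and (20) yields $|\hat K|^2+\rho\lesssim\tau^2$.

In particular χ is bounded, and hence so are e and e⁻¹. It follows that Ric(ḡ)=O(τ²) in the frame $E_i$. Also $|S_{ij}|\lesssim\rho\lesssim\tau^2$. The trace-free part of (18) now reads $\partial_t\hat K=-3\hat K+O(\tau^2)$, so $\hat K=O(\tau^2)$. Using (18) once more gives $\partial_tK=O(\tau^2)$. We conclude that

$$|e|+|e^{-1}|+\tau^{-1}|\chi|+|\partial_\tau\chi|\le C \tag{21}$$

on the whole interval of existence, with C depending only on the data.

**Step 3: the distribution function.** By (21), the force field in (19) is O(|v|) and has bounded divergence. Since $\int Q(f,f)\,dv=0$, the norm $\|f\|_1$ stays bounded.

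As b=1, we have $r\sqrt s\,\sigma\lesssim p^0q^0$. Then (2) and (4) give

$$-\frac d{d\tau}\|\langle v\rangle f\|_1\lesssim(1+\|f\|_1)\,\|\langle v\rangle f\|_1 .$$

So $\|\langle v\rangle f\|_1$ is bounded too. For j≤n put

$$y_j^2=\sum_{|\beta|\le j}\|\langle v\rangle^{2n+4}(p^0)^{|\beta|}\partial_v^\beta f\|_2^2 .$$

These weights are nondecreasing in τ. The coefficients of (19) do not depend on x, so by (10) the transport commutators are $O(y_j)$. We estimate the collision terms by (5), (6) and Lemma 6 without its last term. This gives

$$-\frac{dy_0}{d\tau}\lesssim(1+\|\langle v\rangle f\|_1)\,y_0,\qquad-\frac{dy_j}{d\tau}\lesssim y_j+\sum_{i=0}^jy_i\,y_{j-i}\quad(j\ge1).$$

The first inequality bounds y₀. For j≥1, the second is linear in $y_j$ once $y_0,\dots,y_{j-1}$ are bounded. By induction all $y_j$ are bounded, with no smallness assumption.

Since $\|f\|_{n,\tau}\lesssim y_n$, the solution exists on (0,1]. As n was arbitrary, f is bounded in the Schwartz space, uniformly in τ. The solution is also smooth in τ, by repeated differentiation of the equations. Here we use that, in the variable p, the operator 𝒞 is a time-independent continuous bilinear map on the Schwartz space.

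**Step 4: passage to Σ.** The iteration in Step 1 can be written without choosing a frame. Its unknowns are then

* the endomorphism field taking $e_i(1)$ to $e_i(\tau)$,
* the tensor $\chi_{ij}\,e_i(1)\otimes e_j(1)$, and
* f, viewed as a function of $v^ie_i(1)\in T\mathsf G$.

Each step of the iteration is built from tensor algebra, Ricci curvature, geodesic sprays and fibre integrals. It therefore commutes with every diffeomorphism that preserves the data. So the solution is invariant under deck transformations and descends to Σ.

On Σ we have η=0 and $w=h_\tau$. Cover Σ by finitely many charts that lift to relatively compact subsets of 𝖦. By (21), $h_\tau$ is uniformly positive definite, and $h_\tau$, $\tau^{-1}\partial_\tau h_\tau$ and $\partial_\tau^2h_\tau$ are bounded in every $H^m$. Since $\Gamma_0=\mathrm{tr}\,\chi=O(\tau)$, the one-form Γ is a gauge source.

The frame of Section 2 differs from the present one by a rotation whose x-derivatives are bounded uniformly in τ. In that frame, x-derivatives of f are therefore combinations of polynomially weighted v-derivatives, which Step 3 controls. So $\|f\|_{n,\tau}$ is bounded for every n, and the solution is regular of every order. ∎

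**Proof of the Main Theorem.** Theorem 3 shows that the homogeneous solution is regular of every order. Theorem 2 gives regular developments for all nearby data, and Theorem 1 gives their completeness and asymptotics. ∎
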